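\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\Cc}{C_c^\infty}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sym}{\mathbf{a}}

\begin{document}
\title[Uniqueness in Elastodynamics with Residual Stress]{Uniqueness in Elastodynamics with Residual Stress from Local Boundary Measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let an elastic body fill a bounded connected open set $\Omega\subset\RR^3$ whose boundary is smooth, and write $\nu$ for the outward unit normal. If the body carries a residual stress, a small displacement $u(t,x)$ obeys $Pu=0$, where
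\begin{equation}\label{system}
\begin{aligned}
Pu&=-\rho\,\partial_t^2u+\nabla\cdot S(u),\\
S(u)&=\nabla u\,R+\lambda(\nabla\cdot u)I+\mu(\nabla u+\nabla u^T).
\end{aligned}
\end{equation}
The density $\rho$, the Lam\'e parameters $\lambda,\mu$, and the residual stress tensor $R$ are real and smooth on $\overline\Omega$. The matrix $R$ is symmetric and $\nabla\cdot R=0$. See \cite{Hog86}, \cite{HU03}. We put $G=\mu I+R$ and call $P$ \emph{admissible} if
\begin{equation}\label{positive}
\rho>0,\qquad \lambda+\mu>0,\qquad G>0\qquad\text{on }\overline\Omega.
\end{equation}
Then the quadratic forms
\[
|\xi|_S^2=G\xi\cdot\xi/\rho,\qquad
|\xi|_P^2=|\xi|_S^2+(\lambda+\mu)|\xi|^2/\rho
\]
are dual to Riemannian metrics $g_S$ and $g_P$, which govern shear and compressional waves. Note that $|\xi|_S<|\xi|_P$ for $\xi\ne0$.

The inverse problem is to find the coefficients of $P$ from displacements and tractions observed on a nonempty open set $\Gamma\subset\partial\Omega$ during a time $2T$. Given $f\in\Cc((0,\infty)\times\Gamma)^3$, let $u$ solve $Pu=0$ with boundary value $f$ and $u=0$ for $t\le0$. The data are the local Dirichlet-to-Neumann map
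\[
\Lambda^{\Gamma,2T}:f\mapsto S(u)\nu\,|_{(0,2T)\times\Gamma}.
\]
Let $d_S(x,\Gamma)$ be the infimum of the $g_S$-lengths of curves which start on $\Gamma$ and run through $\Omega$ to $x$. Objects which belong to an operator $P_j$ carry the index $j$.

We prove that the data determine all coefficients as far as shear waves can travel and return.

\begin{Theorem}\label{main}
Let $P_1$ and $P_2$ be admissible, let $\Gamma\subset\partial\Omega$ be open and nonempty, and let $T>0$. If $\Lambda_1^{\Gamma,2T}=\Lambda_2^{\Gamma,2T}$, then
\[
\rho_1=\rho_2,\qquad\lambda_1=\lambda_2,\qquad\mu_1=\mu_2,\qquad R_1=R_2
\]
at every $x\in\Omega$ with $d_{S,1}(x,\Gamma)<T$.
\end{Theorem}

The residual stress need not be small, and nothing is assumed about convexity, conjugate points, or trapping. The bound $T$ cannot be replaced by $\kappa T$ with a constant $\kappa>1$; see Remark~\ref{sharp}. Since $d_S(\cdot,\Gamma)$ is bounded, we obtain global uniqueness.

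\begin{Corollary}\label{global}
If $T>\sup_\Omega d_{S,1}(\cdot,\Gamma)$ and $\Lambda_1^{\Gamma,2T}=\Lambda_2^{\Gamma,2T}$, then the densities, the Lam\'e parameters, and the residual stresses of the admissible operators $P_1$ and $P_2$ agree on $\overline\Omega$.
\end{Corollary}

Hansen and Uhlmann \cite[Theorem~1.1]{HU03} showed that measurements on all of $\RR\times\partial\Omega$ determine the lens maps of $g_S$ and $g_P$, provided that $\lambda,\mu>0$ and $|R|\le\varepsilon\mu$, with $\varepsilon$ small in terms of a priori bounds. (Their traction contains the additional term $R\nu$, which is read off at $f=0$.) For strictly convex metrics near the Euclidean one they deduced that each metric is determined up to its own diffeomorphism. Corollary~\ref{global} contains both statements. Rachele \cite{Rac03} obtained travel times in the absence of caustics, and material parameters at the boundary. Sharafutdinov and Wang \cite{SW} studied small residual stresses in a known background. We know of no earlier theorem which recovers $R$ in the interior from the Dirichlet-to-Neumann map for general smooth media.

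More was known for $R=0$. The wave speeds were recovered under geometric assumptions in \cite{Rac00} and \cite{SUV18}. Recently the static problem with data on the whole boundary was solved in \cite{Ope26a} and \cite{DD26}. Diao, Dong, Durdiev, and Zhou \cite{DDDZ26} then proved Corollary~\ref{global} for strongly convex media of finite smoothness when $R=0$, $\Gamma=\partial\Omega$, and $T$ exceeds the shear filling times of both media. Their proof uses complex geometrical optics for a system with principal part $\Delta$. Theorem~\ref{main} appears to be new even for $R=0$, because $\Gamma$ and $T$ are arbitrary.

For the scalar wave equation, results of this kind come from Belishev's boundary control method \cite{Bel87} and Tataru's unique continuation theorem \cite{Tat95}. The method extends to Lam\'e type systems whose modes split \cite{Fom16}. For the true Lam\'e system there is a well-known obstacle: waves spread with the fast speed, but controllability holds in general only in the region filled by the slow waves \cite{BL02}. We take from this method an operator $U$ which maps the waves of one medium to those of the other, and we study the support of its kernel. Unique continuation restricts the normals of the support. Normals which pair a fast speed with a slow one are excluded by an argument resting on the connectedness of the sphere $S^2$. Hence the width of the support grows at a rate controlled by the difference of the principal symbols. This difference is in turn bounded by the width, and so the width is zero.

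The bound by the width is obtained from moments of the kernel, exact reproduction of special solutions, and interpolation. That scheme, and its use at a ball touching the frontier of the known region, are adapted from the solution of the anisotropic Calder\'on problem in \cite{Ope26b}. No result of that paper is used.

Unique continuation is treated in section~\ref{sec:uc}, with the Carleman estimate postponed to section~\ref{sec:carleman}. In section~\ref{sec:bdry} we determine the Taylor series of the coefficients on $\Gamma$. The operator $U$ is constructed in section~\ref{sec:U} and shown to be local in section~\ref{sec:local}. Theorem~\ref{main} follows in section~\ref{sec:proof}.

\section{Unique Continuation}\label{sec:uc}

In this section $M\subset\RR^3$ is a bounded smooth domain, \eqref{positive} holds on $\overline M$, and $\nabla\cdot R=0$ is not required. We omit the number of components from the notation for function spaces.

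The operator $A=-\rho^{-1}\nabla\cdot S$ has the principal symbol
\begin{equation}\label{symbol}
\sym(x,\xi)=|\xi|_S^2\,I+\rho^{-1}(\lambda+\mu)\,\xi\otimes\xi,
\end{equation}
with eigenvalues $|\xi|_S^2$ and $|\xi|_P^2$. By G\aa rding's inequality and elliptic regularity, $A$ with domain $H^2\cap H_0^1$ is self-adjoint and bounded below in $L^2(M,\rho\,dx)$. Thus the initial boundary value problem is well posed. We put
\[
E(t)=\cos(t\sqrt A).
\]
Up to first order terms, $\rho Au$ equals $-\nabla\cdot(\nabla u\,G)-\nabla((\lambda+\mu)\nabla\cdot u)$. The usual energy argument, with the positive density
\[
\rho|\partial_tu|^2+(\nabla u\,G):\nabla u+(\lambda+\mu)(\nabla\cdot u)^2+|u|^2,
\]
shows that supports propagate with Euclidean speed at most the maximum of $|\xi|_P$ over $x\in\overline M$, $|\xi|=1$.

Write $z=(t,x)$, $\zeta=(\tau,\xi)$, and $q_{S/P}(x,\zeta)=|\xi|_{S/P}^2-\tau^2$. We call $\zeta$ \emph{characteristic} if $q_Sq_P=0$. It is essential below that covectors between the two characteristic cones are noncharacteristic.

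\begin{Proposition}\label{uc}
Let $N$ be noncharacteristic at $z_0\in\RR\times M$, let $\kappa>0$, and let $Z\subset\RR\times M$ be an open neighbourhood of $z_0$. There are $\eta>0$ and a neighbourhood $Z'$ of $z_0$ such that every $u\in L^2_{\rm loc}(Z)$ with $Pu=0$ and
\begin{equation}\label{onesided}
\supp u\subset\{N\cdot(z-z_0)\le\kappa|z-z_0|^2+\eta\}
\end{equation}
vanishes in $Z'$.
\end{Proposition}

For $R=0$ see \cite{EINT02}. We follow the method of \cite{Tat95}, \cite{Hor97}, \cite{RZ98}. Take $z_0=0$ and put, with $D=-i\partial$,
\[
\psi(z)=N\cdot z+\gamma(N\cdot z)^2-(2\kappa+1)|z|^2,\qquad
Q=e^{-\varepsilon hD_t^2/2}\,e^{\psi/h}.
\]
Norms without index are $L^2$ norms.

\begin{Lemma}\label{carleman}
There are $\gamma,\varepsilon,r,\delta,C>0$ such that, for small $h>0$ and all $u\in\Cc(\{|z|<r\})$,
\[
\|Qu\|\le C\sum_{|\alpha|\le2}\|e^{\psi/h}\partial^\alpha Pu\|
+Ce^{-\delta/h}\sum_{|\alpha|\le4}\|e^{\psi/h}\partial^\alpha u\|.
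\]
\end{Lemma}

The proof is given in section~\ref{sec:carleman}.

\begin{proof}[Proof of Proposition~\ref{uc}]
Decrease $r$ so that $\gamma|N|r\le1$ and $\{|z|\le r\}\subset Z$. Put $8\eta=\min(\delta,r^2/4)$. Mollification in $t$ preserves the equation and, since $A$ is elliptic, gives smooth solutions. So we may assume that $u$ is smooth and that \eqref{onesided} holds in $|z|\le r$ with $2\eta$ in place of $\eta$. There
\[
\psi\le2(N\cdot z)_+-(2\kappa+1)|z|^2\le4\eta-|z|^2\quad\text{on }\supp u.
\]
Let $\chi\in\Cc(\{|z|<r\})$ equal $1$ for $|z|\le r/2$. Lemma~\ref{carleman} gives $\|Q\chi u\|=O(e^{-4\eta/h})$.

Let $g$ be a Schwartz function whose Fourier transform has compact support. Then $\|e^{\varepsilon hD_t^2/2}g\|$ stays bounded as $h\to0$. Hence
\[
\Phi(\sigma)=\int e^{\sigma(\psi+4\eta)}\chi u\cdot g\,dz
\]
is bounded for $\sigma=1/h>0$. It is entire of exponential type and bounded on the imaginary axis. By the Phragm\'en--Lindel\"of theorem in two quadrants, it is bounded in the right half plane. By the Paley--Wiener theorem, the push-forward of $\chi u\cdot g\,dz$ under $\psi+4\eta$ is supported in $(-\infty,0]$. The functions $g$ are dense in $L^2$, so $u=0$ in $Z'=\{|z|<r/2,\ \psi>-4\eta\}$.
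\end{proof}

\begin{Corollary}\label{ucglobal}
Let $O\subset M$ be open and nonempty.
\begin{enumerate}
\item[(a)] If $Au=0$ in a connected open set containing $O$, and $u=0$ in $O$, then $u=0$.
\item[(b)] If $f\in L^2(M)$ and $E(t)f=0$ in $O$ for $|t|<s$, then $f=0$ where $d_S(x,O)<s$. Here $d_S$ is the length distance of $g_S$ in $M$.
\end{enumerate}
\end{Corollary}

\begin{proof}
By Proposition~\ref{uc}, a $C^2$ function has a characteristic differential at every local extremum of its restriction to the support of a solution. If (a) failed, a ball disjoint from $\supp u$ would touch $\supp u$. This is impossible because $(0,\xi)$ is noncharacteristic for $\xi\ne0$.

For (b) put $u=E(t)f$ and $\theta(x)=\inf\{|t|:(t,x)\in\supp u\}$. Let $d=d_S(\cdot,x_0)$, and let $\{d<\delta\}\Subset M$ be a normal geodesic ball. We claim that $\theta\ge\theta(x_0)-d$ in this ball. Otherwise, for small $\varepsilon>0$, the function
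\[
(t^2+\varepsilon^2)^{1/2}+(1+\varepsilon)d+\varepsilon d/(\delta-d)
\]
has on $\supp u\cap\{d<\delta\}$ a minimum smaller than $\theta(x_0)$. It is attained at a point with $x\neq x_0$. There the differential satisfies $|\tau|<1<|\xi|_S<|\xi|_P$, a contradiction. Applying the claim along curves we get $\theta(x)\ge s-d_S(x,O)$, which proves (b).
\end{proof}

\section{Determination at the Boundary}\label{sec:bdry}

Boundary determination in elastodynamics is studied in \cite{Rac03}, \cite{dHNZ}, and \cite{ISSW26}. We need all derivatives of all coefficients under \eqref{positive} alone, so we give a proof. As in \cite{dHNZ} we use a Laplace transform in time.

\begin{Proposition}\label{jets}
If $\Lambda_1^{\Gamma,2T}=\Lambda_2^{\Gamma,2T}$, then the coefficients of $P_1$ and $P_2$ agree to infinite order on $\Gamma$.
\end{Proposition}

\begin{proof}
For large $s$ the symmetric bilinear forms
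\[
\BB_j(u,v)=\int_\Omega\big(S_j(u):\nabla v+s^2\rho_j\,u\cdot v\big)\,dx
\]
are uniformly coercive on $H_0^1$ for the norm $\|u\|_{(s)}=\|\nabla u\|+s\|u\|$. Let $f,g\in\Cc(\Gamma)$. Let $u_j$ solve $(A_j+s^2)u_j=0$ with boundary value $f$, and let $v$ solve $(A_2+s^2)v=0$ with boundary value $g$.

Fix $0\le\theta\in\Cc((0,T))$ with integral $1$. The waves with boundary value $\theta(t)f$ are $O(e^{Ct}\|f\|_{C^2})$ in $H^2(\Omega)$, and their tractions agree on $\Gamma$ for $t<2T$. Their Laplace transforms are $u_j\int e^{-st}\theta\,dt$, and the last factor is at least $e^{-sT}$. Since $\BB_2(u_1,v)=\BB_2(u_2,v)$, Green's formula gives
\begin{equation}\label{alessandrini}
\begin{split}
(\BB_1-\BB_2)(u_1,v)&=\int_\Gamma\big(S_1(u_1)-S_2(u_2)\big)\nu\cdot g\\
&=O\big(e^{-sT}\|f\|_{C^2}\|g\|_{C^0}\big).
\end{split}
\end{equation}

Assume, for some $k\ge0$, that the derivatives of order less than $k$ of the coefficients agree on $\Gamma$. Place a given point of $\Gamma$ at $0$, with inward normal $e_3$. Let $d$ be the distance to a compact neighbourhood of $0$ in $\Gamma$. Then $\rho_1-\rho_2=O(d^k)$ in $\Omega$, and $\rho_1-\rho_2=d^k(\dot\rho+O(|x|))$ near $0$ with a constant $\dot\rho$. Define $\dot\lambda,\dot\mu,\dot G$ in the same way. By induction it suffices to show that these constants vanish.

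Freeze the coefficients at $0$ and extend all products bilinearly to complex vectors. Let $\xi'\neq0$ be real and orthogonal to $e_3$. For $i\in\{S,P\}$ determine
\[
\xi_i=\xi'+z_ie_3,\qquad\eta_i=\xi'+w_ie_3,\qquad\IM z_i>0>\IM w_i,
\]
by $|\xi_i|_{i,1}^2=|\eta_i|_{i,2}^2=-1$. Let either $\xi=\xi_S$ and $a\cdot\xi=0$, or $\xi=a=\xi_P$. Choose $(\eta,b)$ likewise from $\eta_S,\eta_P$. With $\ell=s^{-2/3}$ and a real $\chi\in\Cc(\RR^3)$, $\chi(0)=1$, put
\[
u^0=\chi(x/\ell)\,e^{is\xi\cdot x}a,\qquad v^0=\chi(x/\ell)\,e^{-is\eta\cdot x}b.
\]
Let $f,g$ be their boundary values. On their supports $sx_3=sd+o(1)$. Put $\omega=e^{\varepsilon sd}$ with a small fixed $\varepsilon>0$. Then $\|\omega u^0\|_{(s)}=O(s^{1/2}\ell)$. The plane wave solves the frozen equation, and therefore
\[
s^{-1}\|\omega(A_1+s^2)u^0\|=O\big(\ell+(s\ell)^{-1}\big)s^{1/2}\ell=o(s^{1/2}\ell).
\]
For $w=u_1-u^0\in H_0^1$ we have
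\[
\BB_1(w,\omega^2\bar w)=\BB_1(\omega w,\omega\bar w)+O(\varepsilon)\|\omega w\|_{(s)}^2.
\]
Coercivity gives $\|\omega w\|_{(s)}=o(s^{1/2}\ell)$. The same estimates hold for $v^0$ and $v-v^0$. Since $d^k\le Cs^{-k}\omega^2$, \eqref{alessandrini} implies
\[
s^{k-1}\ell^{-2}(\BB_1-\BB_2)(u^0,v^0)\to0.
\]
In the variables $y'=x'/\ell$ and $\sigma=sd$, dominated convergence identifies the limit as the nonzero number $\int\chi(y',0)^2dy'\int_0^\infty\sigma^ke^{i(\xi-\eta)\cdot e_3\,\sigma}d\sigma$ times the left hand side of
\begin{equation}\label{born}
\dot\lambda(a\cdot\xi)(b\cdot\eta)+\dot\mu(a\cdot\eta)(b\cdot\xi)
+(\dot G\xi\cdot\eta+\dot\rho)\,a\cdot b=0.
\end{equation}

Take $\xi'$ small, so that $z_S\ne z_P$, $\xi_P\cdot\xi_P\neq0$, and $\eta_P\cdot\eta_P\ne0$. Put $m=e_3\times\xi'$. Then $m\cdot(\xi_i\times\eta_j)=(z_i-w_j)|m|^2\ne0$. The choice $\xi=\xi_S$, $\eta=\eta_S$, $a=b=m$ gives
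\begin{equation}\label{SH}
\dot G\xi_S\cdot\eta_S+\dot\rho=0.
\end{equation}
Next, $a=m\times\xi_S$ and $b=m\times\eta_S$ give $\dot\mu=0$. Then $a=\xi=\xi_P$ and $b=m\times\eta_S$ give $\dot G\xi_P\cdot\eta_S+\dot\rho=0$. Subtracting \eqref{SH} we get $\dot Ge_3\cdot(\xi'+w_Se_3)=0$. As $\dot G$ is real, $w_S$ is not, and $\xi'$ varies, $\dot Ge_3=0$. Now \eqref{SH} says that $\dot G\xi'\cdot\xi'+\dot\rho=0$ for all small $\xi'\neq 0$. Hence $\dot\rho=0$ and $\dot G=0$. Finally $a=\xi_P$, $b=\eta_P$ give $\dot\lambda=0$.
\end{proof}

\section{The Intertwining Operator}\label{sec:U}

From now on $\Lambda_1^{\Gamma,2T}=\Lambda_2^{\Gamma,2T}$. In this section and the next, functions are real.

Push $\partial\Omega$ slightly outward near a chosen point of $\Gamma$. This gives a bounded smooth domain $M\supset\Omega$ which contains the point, with $M\cap\partial\Omega\Subset\Gamma$. Put $O_0=M\setminus\overline\Omega$. By Proposition~\ref{jets} the two sets of coefficients have smooth extensions to $\overline M$ which satisfy \eqref{positive} and agree in $O_0$. We do not require $\nabla\cdot R_j=0$ in $O_0$. The operators $A_j$, $E_j(t)$ and the inner products $(\cdot,\cdot)_j$ of $L^2(M,\rho_jdx)$ now refer to $M$.

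\begin{Lemma}\label{interior}
If $g\in\Cc(O_0)$ and $|t|<2T$, then $E_1(t)g=E_2(t)g$ in $O_0$.
\end{Lemma}

\begin{proof}
Let $\varphi\in\Cc((0,\infty)\times O_0)$, and solve $(\partial_t^2+A_j)u_j=\varphi$ in $M$ with zero initial and boundary values. The trace of $u_1$ on $\partial\Omega$ is smooth and supported in a compact part of $\Gamma$. Inside $\Omega$, replace $u_1$ by the $P_2$-wave with this trace. The resulting function is smooth in $t$ with values in $H_0^1(M)$. For $t<2T$ the traction on $\Gamma$ is unchanged, so by Green's formula the function is a weak solution of the problem for $u_2$. Thus $u_1=u_2$ in $O_0$ for $t<2T$. It remains to note that $\partial_tu_j(t)=\int_0^tE_j(t-t')\varphi(t')\,dt'$ and that $E_j$ is even.
\end{proof}

Define the open set
\[
X=\{x\in M:\ d_{S,1}(x,O_0)<T,\ d_{S,2}(x,O_0)<T\}.
\]

\begin{Proposition}\label{intertwiner}
There is a bounded operator $U:L^2(M,\rho_2dx)\to L^2(M,\rho_1dx)$ with the following properties. They also hold with $U,U^*$ and the indices $1,2$ interchanged.
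\begin{enumerate}
\item[(a)] $Ug=g$ if $g$ vanishes outside $O_0$.
\item[(b)] For each compact $Y\subset X$ there is $t_0>0$ such that $U^*Uf=f$ and $E_1(t)Uf=UE_2(t)f$ if $\supp f\subset Y$ and $|t|<t_0$.
\item[(c)] If $f\in\Cc(X)$, then $Uf$ is smooth, $A_1Uf=UA_2f$, and
\begin{equation}\label{agmon}
\|Uf\|_{L^\infty}\le C\|f\|_{L^2}^{1/4}\|f\|_{H^2}^{3/4}.
\end{equation}
\end{enumerate}
\end{Proposition}

\begin{proof}
For $\varphi\in\Cc((-T,T)\times O_0)$ put $J_j\varphi=\int E_j(t)\varphi(t)\,dt$. Let $\mathcal H_j^s$ be the closure of the set of those $J_j\varphi$ with $\varphi$ supported in $|t|<s$. The identity
\begin{equation}\label{cosine}
2E_j(t)E_j(t')=E_j(t+t')+E_j(t-t')
\end{equation}
and Lemma~\ref{interior} show that $(J_j\varphi,J_j\varphi)_j$ does not depend on $j$. This is a form of Blagoveshchenskii's identity. So $J_2\varphi\mapsto J_1\varphi$ defines a unitary map $\mathcal H_2^T\to\mathcal H_1^T$. Let $U$ be its extension by zero on the orthogonal complement. Interchanging the media gives $U^*$.

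Letting $\varphi$ tend to $\delta(t)g$, $g\in\Cc(O_0)$, proves (a).

A function $w$ is orthogonal to $\mathcal H_j^s$ exactly when $E_j(t)w=0$ in $O_0$ for $|t|<s$. By Corollary~\ref{ucglobal}(b) there is $s<T$ such that all $L^2$ functions supported in $Y$ belong to $\mathcal H_1^s\cap\mathcal H_2^s$. If $\varphi$ is supported in $(-s,s)\times O_0$ and $|t|<T-s$, then \eqref{cosine} gives
\[
2E_j(t)J_j\varphi=J_j\big(\varphi(\cdot+t)+\varphi(\cdot-t)\big).
\]
This proves (b).

For $f\in\Cc(X)$, (b) implies $2t^{-2}(I-E_1(t))Uf\to UA_2f$ as $t\to0$. Testing with eigenfunctions, we see that $Uf$ is in the domain of $A_1$ and $A_1Uf=UA_2f$. By iteration $Uf$ is smooth. Moreover $\|Uf\|_{H^2}\le C\|f\|_{H^2}$, and \eqref{agmon} follows from Agmon's inequality $\|u\|_{L^\infty}\le C\|u\|_{L^2}^{1/4}\|u\|_{H^2}^{3/4}$.
\end{proof}

Taking adjoints in (b) we obtain, for \emph{all} $f\in L^2(M)$,
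\begin{equation}\label{adjoint}
E_1(t)Uf=UE_2(t)f\quad\text{on }Y,\qquad|t|<t_0.
\end{equation}

Let $\OO$ be the largest open subset of $X$ on which the coefficients agree and on which $Uf=f$ for every $f\in L^2(M)$. By (a) for $U^*$, it contains $O_0$. If $g\in\Cc(\OO)$, then $U^*g=g$ by duality, and $Ug=UU^*g=g$.

Let $K(t,x,y)$ be the distribution kernel on $\RR\times X\times X$ of the form $(E_1(t)Uf,g)_1$, where $f=f(y)$ and $g=g(x)$. Near $t=0$ this form also equals $(f,E_2(t)U^*g)_2$. Our main object is the relatively closed set
\[
F=\{(x,y)\in X\times X:\ (0,x,y)\in\supp K\}.
\]
Interchanging the media interchanges $x$ and $y$.

\begin{Proposition}\label{normals}
\emph{(a)} If $(x,y)\in F$ and one of $x,y$ lies in $\OO$, then $x=y$.

\emph{(b)} Let $\phi$ be $C^2$ near $(x,y)\in F$, and let $\phi|_F$ have a local maximum there. Then, at this point,
\begin{equation}\label{types}
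|\partial_x\phi|_{i,1}=|\partial_y\phi|_{j,2}\quad\text{for some }i,j\in\{S,P\}.
\end{equation}
The first norm is taken at $x$ and the second at $y$.
\end{Proposition}

\begin{proof}
Let $y\in\OO$ and $x\ne y$. For $f$ supported near $y$ we have $E_1(t)Uf=E_1(t)f$. By finite speed of propagation this vanishes in a fixed neighbourhood of $(0,x)$. With symmetry this gives (a).

In (b) we may assume that the maximum is strict. Maximize $\phi-kt^2$ over the intersection of $\supp K$ with a small compact neighbourhood of $(0,x,y)$. As $k\to\infty$ the maximum points $(t_k,x_k,y_k)$ tend to $(0,x,y)$. Fix a large $k$, and put $z_k=(t_k,x_k)$ and $N=(-2kt_k,\partial_x\phi(x_k,y_k))$. The points $(z,y')\in\supp K$ near $(z_k,y_k)$ satisfy
\[
N\cdot(z-z_k)\le\kappa|z-z_k|^2+C|y'-y_k|.
\]
Suppose that $N$ is noncharacteristic for $P_1$. Then Proposition~\ref{uc} applies to $E_1(t)Uf$ for all smooth $f$ supported in a small ball about $y_k$. These waves vanish in a neighbourhood of $z_k$ which does not depend on $f$. This contradicts $(z_k,y_k)\in\supp K$. Hence $|2kt_k|=|\partial_x\phi|_{i,1}$ at $(x_k,y_k)$ for some $i$. The waves $E_2(t)U^*g$ give in the same way $|2kt_k|=|\partial_y\phi|_{j,2}$ for some $j$. Pass to the limit along a subsequence on which $i$ and $j$ are constant.
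\end{proof}

\section{Propagation of Locality}\label{sec:local}

This section is devoted to the following continuation result.

\begin{Proposition}\label{extend}
If $B\subset\OO$ is an open ball and $p\in X\cap\partial B$, then $p\in\OO$.
\end{Proposition}

Let $n$ be the outward unit normal of $B$ at $p$. By continuity the coefficients of the two media agree at $p$. We first localize $U$.

\begin{Lemma}\label{proper}
For every open neighbourhood $W$ of $p$ there is a neighbourhood $V$ of $p$ such that $Uf=0$ in $V$ whenever $f\in L^2(M)$ vanishes in $W$, and such that $(x,y)\in F$, $x\in V$ imply $y\in\overline W$.
\end{Lemma}

\begin{proof}
Let $f=0$ in $W$. If $x\in B$ and $(t,x)$ lies in a small neighbourhood of $(0,p)$, independent of $f$, then \eqref{adjoint} and finite speed of propagation give
\[
E_1(t)Uf=UE_2(t)f=E_2(t)f=0.
\]
Proposition~\ref{uc} with $N=(0,-n)$ shows that $E_1(t)Uf$ vanishes in a neighbourhood of $(0,p)$ which is independent of $f$. Both assertions follow.
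\end{proof}

In particular $y\to p$ when $(x,y)\in F$ and $x\to p$. Fix $W\Subset X$ and an open ball $V\subset W$ about $p$ as in the lemma. The part of $F$ over a compact subset of $V$ is compact. Replace $B$ by a smaller ball, tangent to it at $p$, so that
\[
\overline B\subset V,\qquad\overline B\setminus\{p\}\subset\OO.
\]
Let $d$ be the signed Euclidean distance to $\partial B$, positive outside $B$.

The next lemma disposes of the cases $i\ne j$ in \eqref{types}.

\begin{Lemma}\label{tangent}
$|y-x|=o(d(x)_+)$ as $x\to p$ with $(x,y)\in F$.
\end{Lemma}

\begin{proof}
We begin with a linear bound. Let $(x_0,y_0)\in F$ and $b\in B$, with $x_0$ and $b$ close to $p$. Suppose that $\ell:=|y_0-b|>C_1|x_0-b|$, where $C_1\ge1$. Then
\[
\phi(x,y)=\ell-|y-y_0|^2/\ell-C_1|x-b|
\]
is positive at $(x_0,y_0)$, and $\{\phi\ge0\}$ is a compact subset of $X\times X$. At a maximum point of $\phi|_F$ we have $|y-y_0|<\ell$. So $y\ne b$, and $x\neq b$ by Proposition~\ref{normals}(a). There $|\partial_x\phi|=C_1$ and $|\partial_y\phi|\le2$. This contradicts \eqref{types} if $C_1$ is large in terms of the metrics. Hence $|y_0-b|\le C_1|x_0-b|$, and by symmetry $|x_0-b|\le C_1|y_0-b|$. Let $b$ tend to the point of $\overline B$ nearest to $x_0$, respectively $y_0$. We obtain, for $(x,y)\in F$ with $x$ near $p$,
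\begin{equation}\label{cone}
|y-x|\le(C_1+1)\,d(x)_+,\qquad d(x)_+\le C_1\,d(y)_+.
\end{equation}

Let $\Sigma\subset\RR^3$ consist of $0$ and of all limits of $(y_k-x_k)/d(x_k)$, where $(x_k,y_k)\in F$, $d(x_k)>0$, and $x_k\to p$. We must show that $\Sigma=\{0\}$. By \eqref{cone}, $\Sigma$ is compact and $1+n\cdot w\ge1/C_1$ for $w\in\Sigma$. Thus the support function $H(\beta)=\max_{w\in\Sigma}\beta\cdot w$ is continuous, and
\begin{equation}\label{Hbounds}
H\ge0,\qquad H(-n)<1.
\end{equation}

For $\beta\in S^2$ put $\alpha=\beta+H(\beta)n$. We claim that, with norms taken at $p$,
\begin{equation}\label{limit}
|\alpha|_i=|\beta|_j\quad\text{for some }i,j\in\{S,P\}.
\end{equation}
This is clear if $H(\beta)=0$. Otherwise choose $(x_k,y_k)$ as above with $\beta\cdot(y_k-x_k)/d_k\to H(\beta)$, where $d_k=d(x_k)$. Maximize
\[
\phi_k(x,y)=\beta\cdot(y-x)-H(\beta)d(x)-|x-x_k|^2/d_k
\]
on $F\cap\{|x-x_k|\le d_k/2\}$. On this set $\beta\cdot(y-x)-H(\beta)d(x)\le o(d_k)$ by the definition of $H$, while $\phi_k(x_k,y_k)=o(d_k)$. So the maximum points satisfy $|x-x_k|=o(d_k)$. They are therefore local maxima on $F$, and there $d\phi_k\to(-\alpha,\beta)$. Now \eqref{limit} follows from \eqref{types}.

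By \eqref{limit}, the sphere $S^2$ is the union of the three closed sets
\[
\{|\alpha|_S=|\beta|_P\},\quad\{|\alpha|_P=|\beta|_S\},\quad
\{|\alpha|_S=|\beta|_S\}\cup\{|\alpha|_P=|\beta|_P\}.
\]
They are pairwise disjoint, because $|\xi|_S<|\xi|_P$ for $\xi\ne0$. Since $S^2$ is connected, one of them is the whole sphere. By \eqref{Hbounds} the first does not contain $-n$ and the second does not contain $n$. So it is the third. Consequently, for every $\beta$,
\[
H(\beta)=0\quad\text{or}\quad H(\beta)=-2\langle\beta,n\rangle_i/|n|_i^2\ \text{ for some }i.
\]
The last expression is close to $\mp2$ when $\beta$ is close to $\pm n$. By \eqref{Hbounds}, $H$ vanishes near both $n$ and $-n$. Hence $\Sigma=\{0\}$.
\end{proof}

Choose a basis $\beta_1,\beta_2,\beta_3$ of $\RR^3$ such that $\langle\beta_k,n\rangle_i\ne0$ at $p$ for all $k$ and $i=S,P$. For small $s\ge0$ let $D_s\subset V$ be the closed ball $\{d\le s\}$. Define the width of $F$ over $D_s$ by
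\[
r(s)=\max\big\{|\beta_k\cdot(y-x)|:\ (x,y)\in F,\ x\in D_s,\ k=1,2,3\big\}.
\]
The function $r$ is nondecreasing, and it is upper semicontinuous by compactness. The sets $D_s\setminus\OO$ lie in arbitrarily small neighbourhoods of $p$ as $s\to0$. So Proposition~\ref{normals}(a) and Lemma~\ref{tangent} give
\begin{equation}\label{smallo}
r(0)=0,\qquad r(s)=o(s).
\end{equation}

Let $\chi\in\Cc(X)$ equal $1$ near $\overline W$. For $f\in C^\infty(\overline M)$ put $\KK f=Uf|_V$. By Lemma~\ref{proper} this equals $U(\chi f)|_V$. Hence $\KK f$ is smooth, and
\begin{equation}\label{commute}
A_1\KK f=\KK A_2f\quad\text{in }V.
\end{equation}
The distribution $f\mapsto\KK f(x)$ is supported in $\{y:(x,y)\in F\}$.

\begin{Lemma}\label{reproduce}
\emph{(a)} $\KK f=f$ for all rigid motions $f(x)=e+w\times x$.

\emph{(b)} Let $s$ be small, $x\in D_s$, and $k\in\{1,2\}$. If the derivatives of $f$ of order less than $k$ vanish at $x$, then $|\KK f(x)|\le C\,r(s)^k\|f\|_{C^2}$.
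\end{Lemma}

\begin{proof}
For a rigid motion, $A_jf=-\rho_j^{-1}\nabla f\,(\nabla\cdot R_j)$. This function vanishes outside $O_0$ and does not depend on $j$. By Proposition~\ref{intertwiner}(a) and \eqref{commute}, $A_1(\KK f-f)=0$ in $V$. Since $\KK f=f$ in $B$, Corollary~\ref{ucglobal}(a) gives (a).

For (b), let $r'>r(s)$ be small. Multiplication of $f$ by a cutoff at the scale $Cr'$ about $x$ does not change $\KK f(x)$. The product has $L^2$ norm $O(r'^{\,k+3/2})\|f\|_{C^2}$ and $H^2$ norm $O(r'^{\,k-1/2})\|f\|_{C^2}$. Apply \eqref{agmon} and let $r'$ decrease to $r(s)$.
\end{proof}

\begin{Lemma}\label{moments}
There is $C$ such that, for small $s$, $x\in D_s$, and $i=S,P$,
\[
\big|\,|\xi|_{i,1}^2-|\xi|_{i,2}^2\,\big|\le C\,r(s)\,|\xi|^2.
\]
\end{Lemma}

\begin{proof}
Write $r=r(s)\le1$. All estimates are on $D_s$, with constants independent of $s$. For $|\alpha|\le3$ define matrices $m_\alpha(x)$ by
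\[
m_\alpha(x)e=\KK\big((\cdot-x)^\alpha e\big)(x),\qquad e\in\RR^3.
\]
By the binomial formula they are smooth in $V$. They do not depend on $s$. Lemma~\ref{reproduce} gives $m_0=I$, $m_\alpha=O(r)$ for $|\alpha|=1$, and $m_\alpha=O(r^2)$ for $|\alpha|=2,3$. The radii of the balls $D_s$ are bounded below, so the interpolation inequality
\begin{equation}\label{interpolation}
\|m\|_{C^2(D_s)}\le C\|m\|_{C^0(D_s)}^{3/4}\|m\|_{C^8(D_s)}^{1/4}
\end{equation}
holds uniformly. Hence, in $C^2(D_s)$, the first moments are $O(r^{3/4})$ and the second and third moments are $O(r^{3/2})$.

Put $L=\sum_{|\alpha|=1}m_\alpha\partial^\alpha$ and $m(\xi)=\sum_{|\alpha|=1}m_\alpha\xi^\alpha$. Let $f$ range over a bounded set of polynomials of degree at most $3$. Then $\KK f=\sum m_\alpha\partial^\alpha f/\alpha!$, and therefore
\[
A_1\KK f=A_1(I+L)f+O(r^{3/2}).
\]
Lemma~\ref{reproduce}(b), applied to the first order Taylor remainder of $A_2f$, gives
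\[
\KK A_2f=(I+L)A_2f+O(r^2).
\]
By \eqref{commute}, all coefficients of the third order differential operator
\begin{equation}\label{defect}
(A_1-A_2)+(A_1L-LA_2)
\end{equation}
are $O(r^{3/2})$. It follows first that the coefficients of $A_1-A_2$ are $O(r^{3/4})$. The third order part of \eqref{defect} gives $\sym_1m(\xi)-m(\xi)\sym_2=O(r^{3/2})$ for $|\xi|=1$. So $[\sym_1,m(\xi)]=O(r^{3/2})$. Since $\lambda+\mu>0$, \eqref{symbol} and Lemma~\ref{reproduce}(a) yield
\begin{equation}\label{algebra}
[\xi\otimes\xi,m(\xi)]=O(r^{3/2}),\qquad L(w\times x)=0\quad(w\in\RR^3).
\end{equation}

At each point, the left hand sides of \eqref{algebra} are a fixed linear function of the three matrices $m_\alpha$, $|\alpha|=1$. We show that this function is injective. If the commutator vanishes for all $\xi$, then $m(\xi)\xi=m(\xi)^T\xi=l(\xi)\xi$ with a scalar $l(\xi)$. Each $l(\xi)\xi_k$ is a quadratic polynomial, so $l(\xi)=v\cdot\xi$. Write the entries of $m(\xi)-l(\xi)I$ as $\sum_jc_{ijk}\xi_j$. Then $c_{ijk}$ is antisymmetric in $(j,k)$ and in $(i,j)$, hence totally antisymmetric. Thus $L=v\cdot\nabla+c\operatorname{curl}$ at the point, and $L(w\times x)=w\times v+2cw$. This vanishes for all $w$ only if $c=0$ and $v=0$.

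So \eqref{algebra} shows that the first moments are $O(r^{3/2})$. By \eqref{interpolation} they are $O(r^{9/8})$ in $C^2(D_s)$. Returning to \eqref{defect} we get $\sym_1-\sym_2=O(r)$ for $|\xi|=1$. The eigenvalues of these symmetric matrices then differ by $O(r)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{extend}]
We first note that there are $\sigma_0,C_0>0$ with the following property. Let $(x,y)\in F$, $x\ne y$, with $s=d(x)>0$ small. Let $\beta$ be one of the vectors $\pm\beta_k$, and let $0\le\sigma\le\sigma_0$. Then
\begin{equation}\label{slope}
|\beta+\sigma\nabla d(x)|_{i,1}=|\beta|_{j,2}\quad\Longrightarrow\quad\sigma\le C_0\,r(s),
\end{equation}
the norms being taken at $x$ and at $y$. Indeed, $x$ and $y$ are close to $p$, so the equality forces $i=j$ if $\sigma_0$ is small. Since $\langle\beta,n\rangle_i\ne0$, the square of the left hand side differs from $|\beta|_{i,1}^2(x)$ by at least $c\sigma$. The square of the right hand side differs from it by at most $Cr(s)$, by Lemma~\ref{moments} and $|y-x|\le Cr(s)$.

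We now compare $r$ with the $C^2$ functions
\[
b_\eta(s)=\eta\,e^{2C_0s}+\frac{\sigma_0}{6s_0^2}(s-s_0)_+^3,\qquad0\le s\le2s_0.
\]
By \eqref{smallo} we can fix $s_0>0$ so small that \eqref{slope} holds for $s\le2s_0$, that $r(2s_0)<b_0(2s_0)=\sigma_0s_0/6$, and that
\begin{equation}\label{barrier}
2C_0\,b_\eta\le b_\eta'\le\sigma_0\quad\text{on }[0,2s_0]\quad\text{if }0\le\eta\le r(2s_0).
\end{equation}
Let $\eta\ge0$ be the least number for which $r\le b_\eta$ on $[0,2s_0]$. Then $\eta\le r(2s_0)$.

Suppose that $\eta>0$. By upper semicontinuity $r(s)=b_\eta(s)>0$ for some $s$, and necessarily $0<s<2s_0$. Choose $(x,y)\in F$ with $x\in D_s$, and $\beta=\pm\beta_k$, such that $\beta\cdot(y-x)=r(s)$. Then $d(x)>0$ and $b_\eta(s)\le r(d(x))\le b_\eta(d(x))$. As $b_\eta$ is strictly increasing, $d(x)=s$. Therefore
\[
\phi(x',y')=\beta\cdot(y'-x')-b_\eta(d(x'))
\]
has a local maximum on $F$ at $(x,y)$. From \eqref{types} and \eqref{slope} we get $b_\eta'(s)\le C_0b_\eta(s)$, contrary to \eqref{barrier}. Thus $\eta=0$, and $r(s_0)=0$.

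Let $V'$ be the interior of $D_{s_0}$. It is a ball which contains $B$ and $p$. Lemma~\ref{reproduce} gives $Uf=f$ in $V'$ for smooth $f$, hence for all $f\in L^2(M)$. By \eqref{commute}, $A_1=A_2$ in $V'$. For $g\in\Cc(V')$ duality gives $U^*g=(\rho_1/\rho_2)g$, so $g=UU^*g=(\rho_1/\rho_2)g$ in $V'$. Thus $\rho_1=\rho_2$ there. By \eqref{symbol}, also $G_1=G_2$ and $\lambda_1+\mu_1=\lambda_2+\mu_2$. With these equalities the field $u(x)=x$ satisfies
\[
S_1(u)-S_2(u)=-2(\mu_1-\mu_2)I.
\]
The divergence of this tensor vanishes because $A_1=A_2$. So $\mu_1-\mu_2$ is constant in $V'$, and it vanishes in $B$. All coefficients therefore agree in $V'$, and $V'\subset\OO$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

We follow a short curve from $\Gamma$ and show that it cannot leave $\OO$.

Let $x\in\Omega$ with $d_{S,1}(x,\Gamma)<T$. Choose a curve from $\Gamma$ to $x$ of $g_{S,1}$-length less than $T$. Make the constructions of section~\ref{sec:U} at its initial point. After a slight prolongation the curve starts in $O_0\subset\OO$, lies in $M$, and still has length less than $T$.

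Suppose that it has a first point $p'\notin\OO$. Up to $p'$ the two shear metrics agree along the curve. Hence $p'\in X$. Choose $c\in\OO$ so close to $p'$ that the closed ball about $c$ of radius $|c-p'|$ lies in $X$. The largest open ball about $c$ which is contained in $\OO$ has a boundary point in $X\setminus\OO$. This contradicts Proposition~\ref{extend}. Thus $x\in\OO$, and the coefficients agree at $x$.\qed

\begin{Remark}\label{sharp}
Let $\kappa>1$. Take for $\Omega$ the unit ball, $\Gamma=\partial\Omega$, $T=1/2$, and $\rho=1$, $\lambda=\mu=\varepsilon$, $R=(1-\varepsilon)I$. Then $g_S$ is Euclidean. Define a second medium by adding to $\lambda$ a bump of height $\varepsilon$, supported in a fixed compact subset of $\{T<\dist(x,\partial\Omega)<\kappa T\}$. In both media the speed of propagation is at most $(1+3\varepsilon)^{1/2}$. For small $\varepsilon$ no wave reaches the bump and returns before the time $2T$, so the data agree. Hence Theorem~\ref{main} fails with $\kappa T$ in place of $T$ in its conclusion. We do not decide whether a given medium is also determined at the points which compressional waves, but not shear waves, reach before the time $T$.
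\end{Remark}

\section{Proof of Lemma~\ref{carleman}}\label{sec:carleman}

We prove an estimate with a large constant for each of the scalar symbols $q_S,q_P$, and then compose the two. A second large parameter was used for the system with residual stress, with pseudoconvex weights, by Isakov and Kim \cite{IK08}.

The parameters are chosen in the order $\gamma$ large, $\varepsilon$ and $r$ small, $h$ small. The constants $C$ and $c_0$ do not depend on them. Put
\[
\|v\|_k=\|\langle hD\rangle^kv\|,\qquad[u]_k=\sum_{|\alpha|\le k}\|Q(hD)^\alpha u\|.
\]
We write $e_k(u)$ for any quantity bounded by
\[
C'e^{-\delta/h}\sum_{|\alpha|\le k}\|e^{\psi/h}\partial^\alpha u\|,
\]
where $C',\delta>0$ may depend on $\gamma,\varepsilon,r$.

The operator $Q$ commutes with functions of $x$. Since $\psi$ is quadratic and $e^{-\varepsilon hD_t^2/2}\,t=(t+i\varepsilon hD_t)e^{-\varepsilon hD_t^2/2}$, we have
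\begin{equation}\label{conjugate}
Q\,hD_j=\big(hD_j+i\partial_j\psi-\varepsilon(\partial_t\partial_j\psi)hD_t\big)Q.
\end{equation}
Let $q$ be $q_S$ or $q_P$. Then $Q\,q(x,hD)=BQ$, where $B$ is a semiclassical differential operator with principal symbol
\[
b(z,\zeta)=q\big(x,\zeta+i\psi'(z)-\varepsilon\tau\,\partial_t\psi'\big).
\]
The principal symbol of $h^{-1}[B^*,B]$ is $c=2\IM(\overline{\partial_\zeta b}\cdot\partial_zb)$.

Let $z=0$ and $\varepsilon=0$. With the derivatives of $q$ evaluated at $(0,\zeta+iN)$,
\[
c=2\psi''q_\zeta\cdot\overline{q_\zeta}+2\IM(\overline{q_\zeta}\cdot q_z)
\ge4\gamma|N\cdot q_\zeta|^2-C\langle\zeta\rangle^3.
\]
Here $\IM(N\cdot q_\zeta)=2q(0,N)\ne0$. Furthermore $q(0,\zeta)^2+\tau^2|\zeta|^2>0$ for real $\zeta\ne0$. So $1+|b|^2+\tau^2\langle\zeta\rangle^2$, which is independent of $\gamma$, is bounded below by a positive multiple of $\langle\zeta\rangle^4$. Hence there is $c_0>0$ such that, for all large $\gamma$,
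\[
c+\gamma\big(|b|^2+\tau^2\langle\zeta\rangle^2\big)\ge4c_0\gamma\langle\zeta\rangle^4.
\]
The left hand side is a polynomial of degree at most $4$ in $\zeta$, with coefficients continuous in $(z,\varepsilon)$. We choose $\varepsilon,r>0$ so small that the inequality holds with $3c_0$ for $|z|\le4r$, and that there $|\psi'|\le|N|+1$ and $\varepsilon|\psi''|\le1$. For $v\in\Cc(\{|z|<4r\})$ and small $h$, G\aa rding's inequality gives
\begin{equation}\label{garding}
\begin{split}
2c_0\gamma h\|v\|_2^2&\le([B^*,B]v,v)+\gamma h\|Bv\|^2+\gamma h\|hD_tv\|_1^2\\
&\le2\|Bv\|^2+\gamma h\|hD_tv\|_1^2.
\end{split}
\end{equation}

Let $u\in\Cc(\{|z|<r\})$. Take $v=\theta(t)Qu$, where $\theta\in\Cc((-3r,3r))$ equals $1$ on $[-2r,2r]$. The operator $e^{-\varepsilon hD_t^2/2}$ is convolution in $t$ with $(2\pi\varepsilon h)^{-1/2}e^{-t^2/(2\varepsilon h)}$. Therefore
\[
\|\langle t\rangle^2(hD)^\alpha(Qu-v)\|\le e_2(u),\qquad|\alpha|\le2.
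\]
Splitting the frequencies at $|hD_t|^2=c_0/2$ gives
\[
\|hD_tQu\|_1\le(c_0/2)^{1/2}\|Qu\|_1+e_2(u).
\]
So the last term of \eqref{garding} is absorbed, up to $e_2(u)^2$. Moreover $\|Bv\|\le[q(x,hD)u]_0+e_2(u)$, and \eqref{conjugate} gives $[u]_2\le C\|v\|_2+e_2(u)$. We have proved
\begin{equation}\label{scalar0}
(\gamma h)^{1/2}[u]_2\le C[q(x,hD)u]_0+e_2(u).
\end{equation}
Apply this to $(hD)^\alpha u$, $|\alpha|\le2$. The commutators have coefficients independent of $t$ and contribute at most $Ch[u]_3$, which is absorbed. Thus
\begin{equation}\label{scalar2}
(\gamma h)^{1/2}[u]_4\le C[q(x,hD)u]_2+e_4(u).
\end{equation}
Use \eqref{scalar2} with $q=q_P$, and then \eqref{scalar0} with $q=q_S$ for the function $q_P(x,hD)u$. This gives
\begin{equation}\label{product}
\gamma h[u]_4\le C[q_S(x,hD)q_P(x,hD)u]_0+e_4(u).
\end{equation}

Finally let $u$ be vector valued, and put $\tilde p=q_PI-\rho^{-1}(\lambda+\mu)\xi\otimes\xi$. By \eqref{symbol}, $\tilde p\,(\sym-\tau^2I)=q_Sq_PI$. Hence
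\[
-\tilde p(x,hD)\,h^2\rho^{-1}P=q_S(x,hD)q_P(x,hD)I+hP',
\]
where $P'$ is a semiclassical differential operator of order $3$ with coefficients independent of $t$. So \eqref{product} implies
\[
\gamma h[u]_4\le Ch^2[Pu]_2+Ch[u]_3+e_4(u).
\]
As $C$ does not depend on $\gamma$, the middle term is absorbed if $\gamma$ was chosen large enough. Divide by $h$, decrease $\delta$, and use $\|e^{-\varepsilon hD_t^2/2}\|\le1$. The lemma follows.\qed

\begin{thebibliography}{DDDZ26}

\bibitem[Bel87]{Bel87} M.~I. Belishev, \emph{An approach to multidimensional inverse problems for the wave equation}, Dokl. Akad. Nauk SSSR \textbf{297} (1987), 524--527.

\bibitem[BL02]{BL02} M.~I. Belishev and I.~Lasiecka, \emph{The dynamical Lam\'e system: regularity of solutions, boundary controllability and boundary data continuation}, ESAIM Control Optim. Calc. Var. \textbf{8} (2002), 143--167.

\bibitem[DD26]{DD26} H.~Diao and U.~Durdiev, \emph{Unique determination of the Lam\'e parameters in three dimensions}, arXiv:2610.14741.

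\bibitem[DDDZ26]{DDDZ26} H.~Diao, Y.~Dong, U.~Durdiev, and W.~Zhou, \emph{Fixed-frequency and finite-time uniqueness in three-dimensional isotropic elasticity}, arXiv:2611.07642.

\bibitem[dHNZ15]{dHNZ} M.~V. de~Hoop, G.~Nakamura, and J.~Zhai, \emph{Reconstruction of Lam\'e moduli and density at the boundary enabling directional elastic wavefield decomposition}, arXiv:1505.06960.

\bibitem[EINT02]{EINT02} M.~Eller, V.~Isakov, G.~Nakamura, and D.~Tataru, \emph{Uniqueness and stability in the Cauchy problem for Maxwell and elasticity systems}, Stud. Math. Appl., vol.~31, North-Holland, 2002, pp.~329--349.

\bibitem[Fom16]{Fom16} V.~G. Fomenko, \emph{Dynamical inverse problem for the Lam\'e type system (the BC-method)}, J. Math. Sci. (N.Y.) \textbf{214} (2016), 392--421.

\bibitem[Hog86]{Hog86} A.~Hoger, \emph{On the determination of residual stress in an elastic body}, J. Elasticity \textbf{16} (1986), 303--324.

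\bibitem[H\"or97]{Hor97} L.~H\"ormander, \emph{On the uniqueness of the Cauchy problem under partial analyticity assumptions}, Geometrical Optics and Related Topics, Birkh\"auser, 1997, pp.~179--219.

\bibitem[HU03]{HU03} S.~Hansen and G.~Uhlmann, \emph{Propagation of polarization in elastodynamics with residual stress and travel times}, Math. Ann. \textbf{326} (2003), 563--587; arXiv:math-ph/0201037.

\bibitem[IK08]{IK08} V.~Isakov and N.~Kim, \emph{Carleman estimates with second large parameter and applications to elasticity with residual stress}, Appl. Math. (Warsaw) \textbf{35} (2008), 447--465.

\bibitem[ISSW26]{ISSW26} J.~Ilmavirta, M.~Salo, H.~Schl\"uter, and D.~Windisch, \emph{Boundary determination from the anisotropic elastic Dirichlet-to-Neumann map}, arXiv:2611.04856.

\bibitem[Ope26a]{Ope26a} OpenAI, \emph{Global uniqueness for the smooth isotropic elasticity inverse problem}, preprint, September 2026, github.com/openai/math.

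\bibitem[Ope26b]{Ope26b} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, September 2026, github.com/openai/math.

\bibitem[Rac00]{Rac00} L.~V. Rachele, \emph{An inverse problem in elastodynamics: uniqueness of the wave speeds in the interior}, J. Differential Equations \textbf{162} (2000), 300--325.

\bibitem[Rac03]{Rac03} L.~V. Rachele, \emph{Uniqueness in inverse problems for elastic media with residual stress}, Comm. Partial Differential Equations \textbf{28} (2003), 1787--1806.

\bibitem[RZ98]{RZ98} L.~Robbiano and C.~Zuily, \emph{Uniqueness in the Cauchy problem for operators with partially holomorphic coefficients}, Invent. Math. \textbf{131} (1998), 493--539.

\bibitem[SUV18]{SUV18} P.~Stefanov, G.~Uhlmann, and A.~Vasy, \emph{Local recovery of the compressional and shear speeds from the hyperbolic DN map}, Inverse Problems \textbf{34} (2018), 014003.

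\bibitem[SW11]{SW} V.~Sharafutdinov and J.-N. Wang, \emph{Tomography of small residual stresses}, arXiv:1110.5147.

\bibitem[Tat95]{Tat95} D.~Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations \textbf{20} (1995), 855--884.

\end{thebibliography}
\end{document}
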